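\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The motion law of fronts for gradient systems\\ with equal depth multiple-well potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bethuel, Orlandi and Smets proved that the fronts of one-dimensional gradient systems with wells of equal depth are exponentially slow, and conjectured the form of their interaction. We prove this conjecture and derive the motion law, without any spectral assumption on the fronts. For real analytic potentials we obtain the limit system, in which the shapes of the fronts evolve together with their positions. If moreover no interaction coefficient vanishes, which is the generic situation, we identify the sharp interface limit between collisions for arbitrary data of bounded energy. We also prove in that case that every finite energy solution converges to one definite chain of stationary fronts, which separate at an explicit logarithmic rate.
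\end{abstract}

\section{Introduction}

\subsection{The problem}

We consider maps $v:\R\times[0,\infty)\to\R^k$ which solve
\begin{equation}\label{pde}
v_t-v_{xx}=-\nabla V(v),
\end{equation}
the gradient flow of $\E(u)=\int_\R e(u)$, where $e(u)=\frac12|u'|^2+V(u)$. As in \cite{BOS}, the potential is smooth and satisfies
\begin{itemize}
\item[(H$_1$)] $\inf V=0$, and the set of wells $\Sigma=V^{-1}(0)$ is finite, with at least two elements;
\item[(H$_2$)] $\nabla^2V(\sigma)$ is positive definite for each $\sigma\in\Sigma$;
\item[(H$_3$)] $y\cdot\nabla V(y)\ge c|y|^2$ for some $c>0$ and all large $|y|$.
\end{itemize}
These conditions are always in force, and all solutions satisfy $\E(v(0))\le M_0$ for a given $M_0$. The \emph{dissipation} on $[t,t']$ is the number $\int_t^{t'}\!\int_\R|v_t|^2=\E(v(t))-\E(v(t'))$.

Let $\mathcal D(t)$ be the set where $v(\cdot,t)$ is outside a fixed small neighborhood of $\Sigma$. The main theorem of \cite{BOS} provides $K_0=K_0(V,M_0)$ such that, for $R$ larger than a constant depending on $V$ and $M_0$,
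\begin{equation}\label{bos}
\mathcal D(t)\subset\mathcal D(0)+[-R,R]\qquad\text{if }\ 0\le t\le (R/K_0)^2e^{R/K_0}.
\end{equation}
This bounds the speed of the fronts but does not say how they move. The authors of \cite{BOS} single out the motion law for systems as the final aim of the theory. They propose a formula for the interaction, and expect that a proof should require information on the stationary fronts, for instance on their spectrum. Such information is indeed scarce: for a system, stationary fronts may be unstable or degenerate, and they may form continua with singular points. We show that one can do without it.

\subsection{Fronts and chains}

A \emph{front} is here a non-constant finite energy solution of $U''=\nabla V(U)$, heteroclinic or homoclinic. Its \emph{mass} is $S(U)=\E(U)=\int|U'|^2$, and it is \emph{centered} if $\int x|U'|^2=0$. Sets of fronts carry the $H^1$ distance. For $\sigma\in\Sigma$, let $\kappa_\sigma^2$ be the least eigenvalue of $\nabla^2V(\sigma)$, with $\kappa_\sigma>0$. If $\sigma^\pm=U(\pm\infty)$, the limits
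\begin{equation}\label{omega}
\omega^\pm(U)=\lim_{x\to\pm\infty}e^{\kappa_{\sigma^\pm}|x|}\,(U(x)-\sigma^\pm)
\end{equation}
exist and lie in the corresponding eigenspaces (Lemma \ref{tail}). They may vanish.

A \emph{chain} $(U,a)$ consists of wells $\sigma_0,\dots,\sigma_q$, of fronts $U_j$ from $\sigma_{j-1}$ to $\sigma_j$, called its profiles, and of points $a_1<\dots<a_q$. We allow $q=0$. We set $d_j=a_{j+1}-a_j$, $\kappa_j=\kappa_{\sigma_j}$, $S_j=S(U_j)$ and
\begin{equation}\label{force}
F_j=2\kappa_j^2\;\omega^+(U_j)\cdot\omega^-(U_{j+1})\;e^{-\kappa_jd_j},\qquad \Omega=\sum_{j=1}^{q-1}e^{-\kappa_jd_j},
\end{equation}
with $F_0=F_q=0$. The $j$-th pair is \emph{attractive} if $F_j>0$ and \emph{repulsive} if $F_j<0$. A map $u$ is \emph{$\delta$-close} to the chain if $d_j\ge1/\delta$ for all $j$ and
\[
\Big\|u-\sigma_0-\sum_{j=1}^q\big(U_j(\cdot-a_j)-\sigma_{j-1}\big)\Big\|_{H^1(\R)}\le\delta .
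\]
Every solution is close to a chain whenever it dissipates little energy (Lemma \ref{decomp}).

\subsection{The motion law}

Our first result says that $S_j\dot a_j=F_j-F_{j-1}$ to leading order. Nothing beyond (H$_1$)--(H$_3$) is asked of $V$.

\begin{theorem}\label{T1}
Let $\mathcal K$ be a compact set of centered fronts and let $\eta>0$. There exists $\delta>0$ with the following property. Let $1\le t_0<t_1$, and assume that the dissipation of $v$ on $[t_0-1,t_1]$ is at most $\delta$. Assume that, for $t_0\le t\le t_1$, $v(t)$ is $\delta$-close to a chain $(U(t),a(t))$ with profiles in $\mathcal K$, depending measurably on $t$. Then, for each $j$,
\begin{equation}\label{law}
\Big|a_j(t_1)-a_j(t_0)-\int_{t_0}^{t_1}\frac{F_j-F_{j-1}}{S_j}\,dt\Big|\le\eta\Big(1+\int_{t_0}^{t_1}\Omega\,dt\Big).
\end{equation}
\end{theorem}

The force \eqref{force} is the one conjectured in \cite[Section 1.3]{BOS}, with one correction: the rate in the exponential is the square root of the least eigenvalue, not the eigenvalue itself. The constant left undetermined there is explicit once each front is anchored at its center of energy.

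The force is a true leading term under the condition
\begin{itemize}
\item[(H$_4$)] $\omega^+(U)\cdot\omega^-(\tilde U)\neq0$ for all fronts $U,\tilde U$ such that $U(+\infty)=\tilde U(-\infty)$.
\end{itemize}
This always holds if $k=1$. Under (H$_4$), Theorem \ref{T1} applies to every solution and at all times, apart from a bounded number of unit intervals.

\begin{corollary}\label{C1}
Assume {\rm(H$_4$)}. The set $\mathcal M$ of centered fronts of mass at most $M_0$ is compact. Given $\eta>0$, there is $N=N(V,M_0,\eta)$ such that, for every solution, the hypotheses of Theorem \ref{T1} with $\mathcal K=\mathcal M$ hold on every time interval which avoids a union of $N$ intervals of length one.
\end{corollary}

If the fronts are isolated up to translation, the profiles in Theorem \ref{T1} are constant and \eqref{law} is a closed system. Otherwise one also needs the evolution of the profiles. We obtain it under the assumption
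\begin{itemize}
\item[(H$_5$)] either $V$ is real analytic, or $\ker L_U=\R U'$ for every front $U$,
\end{itemize}
where $L_U=-\partial_{xx}+\nabla^2V(U)$ acts on $L^2$. The first alternative, which covers all polynomial potentials, is the main one. Write $\E'(u)=-u''+\nabla V(u)$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R)$. Since the set of fronts may be singular, we define its tangent space at $U$ by
\[
T_U=\big\{\phi\in H^2:\ \langle\E'(u),\phi\rangle=o(\|\E'(u)\|)\ \text{ as }u\to U\text{ in }H^2\big\}.
\]
One has $\R U'\subset T_U\subset\ker L_U$. If the fronts near $U$ form a manifold tangent to $\ker L_U$, then $T_U=\ker L_U$ (see Lemma \ref{tangent}). For $\phi\in\ker L_U$ we set $\omega^\pm(\phi)=\lim_{x\to\pm\infty} e^{\kappa_{\sigma^\pm}|x|}\phi(x)$.

\begin{theorem}\label{T2}
Assume {\rm(H$_5$)}. Let $v_n$ be solutions and $t_n\ge1$ times such that $v_n(t_n)$ is $o(1)$-close to a chain $(U^0,a^n)$ with $q\ge2$ fixed profiles. Set $T_n=1/\Omega(a^n)$. Assume that $T_ne^{-\kappa_jd_j^n}\to\beta_j$ and that, for some $s_0>0$, the dissipation on $[t_n-1,t_n+s_0T_n]$ tends to zero.

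Then, along a subsequence, there are $s_*\in(0,s_0]$ and locally absolutely continuous curves of fronts $U_j(s)$, with $U_j(0)=U_j^0$, such that $v_n(t_n+sT_n)$ is $o(1)$-close to $(U(s),a^n)$, locally uniformly for $s\in[0,s_*)$. For almost every $s$ we have $\dot U_j\in T_{U_j}$ and, for all $\phi\in T_{U_j}$,
\begin{equation}\label{flow}
\langle\dot U_j,\phi\rangle=2\kappa_j\beta_j\,\omega^+(\phi)\cdot\omega^-(U_{j+1})+2\kappa_{j-1}\beta_{j-1}\,\omega^+(U_{j-1})\cdot\omega^-(\phi),
\end{equation}
where $\beta_0=\beta_q=0$. If $s_*<s_0$, then $U(s)$ does not remain in a compact set as $s\to s_*$.
\end{theorem}

The fronts $U_j(s)$ are not centered, so that \eqref{flow} contains the motion of the positions. It is the $L^2$ gradient flow of $-2\sum\kappa_j\beta_j\,\omega^+(U_j)\cdot\omega^-(U_{j+1})$ on the set of fronts. Shapes and positions thus move on the same time scale.

For example, let $V(y_1,y_2)=\frac14(1-|y|^2)^2+\frac{\mu^2}2|y_2|^2$ on $\R\times\mathbb C$, with $0<\mu<1/\sqrt2$. The maps $(\pm\tanh\mu x,\,\sqrt{1-2\mu^2}\,e^{i\vartheta}/\cosh\mu x)$ are fronts. For two profiles evolving within this family, with distance $d$ and phase difference $\Delta$, equation \eqref{flow} reads, in the original time,
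\[
\dot\Delta=-8\mu^2e^{-\mu d}\sin\Delta,\qquad S\,\dot d=-16\mu^2(1-2\mu^2)\,e^{-\mu d}\cos\Delta .
\]
Unless $\Delta=\pi$, a repulsive pair rotates until it becomes attractive. This has no scalar counterpart.

\subsection{Sharp interface limit and large time behavior}

We turn to macroscopic displacements. Given solutions $v^\eps$ of \eqref{pde}, the maps $v_\eps(x,t)=v^\eps(x/\eps,t/\eps^2)$ solve $\partial_tv_\eps-\partial_{xx}v_\eps=-\eps^{-2}\nabla V(v_\eps)$. Their energy density is $e_\eps=\frac\eps2|\partial_xv_\eps|^2+\frac1\eps V(v_\eps)$.

\begin{theorem}\label{T3}
Assume {\rm(H$_4$)} and {\rm(H$_5$)}, and that the sets $\mathcal D(0)$ of the maps $v_\eps$ lie in a fixed bounded interval. Every sequence $\eps\to0$ has a subsequence for which there are numbers $0=\tau_0<\dots<\tau_N<\tau_{N+1}=\infty$, with $N\le N(V,M_0)$, such that the following holds on each interval $(\tau_i,\tau_{i+1})$.
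\begin{enumerate}
\item The map $v^\eps(e^{\tau/\eps})$ is $o(1)$-close to a chain. Its wells, its masses and the signs of its forces do not depend on $\tau$, and
\[
e_\eps(\cdot,\eps^2e^{\tau/\eps})\,dx\rightharpoonup\sum_jS_j\,\delta_{x_j(\tau)} .
\]
\item The vector $x(\tau)$ is the solution of
\begin{equation}\label{proj}
\min\Big\{\sum_jS_j\big(y_j-x_j(\tau_i^+)\big)^2:\ \kappa_j(y_{j+1}-y_j)\ge\tau\ \text{ for all }j\Big\}.
\end{equation}
\item For attractive pairs, $\kappa_j(x_{j+1}(\tau)-x_j(\tau))>\tau$.
\end{enumerate}
The total mass decreases strictly at $\tau_1,\dots,\tau_N$.
\end{theorem}

On the logarithmic time scale, repulsive fronts therefore push each other like growing hard rods. The interval ends, at the latest, when an attractive pair reaches the constraint.

\begin{theorem}\label{T4}
Assume {\rm(H$_4$)} and {\rm(H$_5$)}, and let $v$ be any finite energy solution of \eqref{pde}. There exist $q\ge0$ centered fronts $U_1,\dots,U_q$ forming a chain, and numbers $b_j$, such that
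\[
\Big\|v(t)-\sigma_0-\sum_{j=1}^q\big(U_j(\cdot-\alpha_j\log t-b_j)-\sigma_{j-1}\big)\Big\|_{H^1(\R)}\longrightarrow0\qquad\text{as }t\to\infty .
\]
The $\alpha_j$ are determined by $\alpha_{j+1}-\alpha_j=1/\kappa_j$ and $\sum S_j\alpha_j=0$. All pairs are repulsive, and
\begin{equation}\label{bj}
2\kappa_j^2\,\omega^+(U_j)\cdot\omega^-(U_{j+1})\,e^{-\kappa_j(b_{j+1}-b_j)}=\sum_{i\le j}S_i\alpha_i\qquad(1\le j<q).
\end{equation}
\end{theorem}

The convergence of the profiles is the delicate point here. They are driven by forces of order $1/t$, which are not integrable, along a set which may be singular.

In Section \ref{generic} we show that (H$_4$) and (H$_5$) hold for generic perturbations of any potential. Two things are not claimed. We do not predict what comes out of a collision, nor when an unstable front decays. We also do not assert uniqueness for \eqref{flow} at singular points of the set of fronts.

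\medskip\noindent
{\bf Earlier work.} For the scalar equation with two wells, the motion law is due to Carr and Pego \cite{CP} and Fusco and Hale \cite{FH}. Chen \cite{Ch} treated general data and annihilations. Energy methods were developed by Bronsard and Kohn \cite{BK}, Grant \cite{Gr}, and Otto and Reznikoff \cite{OR}. The closest work to ours is that of Bethuel and Smets \cite{BS,BS2}, who derived the law for \emph{scalar} equations with several wells from the localized energy identity of \cite{BOS}. Their analysis rests on the classification of scalar fronts. Reading the force off the stress between two solitons is an older idea of Manton \cite{Ma}.

For systems, interaction laws of the form \eqref{force} were obtained by invariant manifold methods, see Ei \cite{Ei} and Zelik and Mielke \cite{ZM}. These results concern data near a chain, and require the neutral modes of each front to come from symmetries. Risler \cite{Ri} proved that solutions approach the \emph{set} of chains as $t\to\infty$. Theorem \ref{T4} identifies a single limit and the positions of its fronts. For $q=1$ it follows from the method of Simon \cite{Si}. The genericity argument is of a standard type, close to that of Joly and Risler \cite{JR}. Problem \eqref{proj} is an instance of Moreau's sweeping process \cite{Mo}.

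\subsection{Elements of the proofs}

With the discrepancy $\xi=\frac12|v_x|^2-V(v)$, the localized energy identity of \cite{BOS} takes the form
\begin{equation}\label{local}
\partial_te(v)=\xi_{xx}-|v_t|^2,\qquad \xi_x=v_t\cdot v_x .
\end{equation}
Between two fronts the potential is convex. This lets us compute $\xi$ at the midpoint without linearizing around the fronts (Section \ref{necks}). In the equation for the center of energy, the unknown internal motion of a front enters only through $|v_t|^2$, whose time integral is small. This gives Theorem \ref{T1}.

For Theorem \ref{T2} we reduce the energy to a function $\Gamma+W$ of finitely many variables, where $\Gamma$ is the internal energy and $W$ the interaction. The \L ojasiewicz inequality provides compactness in time. The term $T_n\nabla\Gamma$ need not tend to zero, but Thom's condition shows that it acts only as a normal reaction.

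Theorem \ref{T4} relies on a monotonicity formula in the frames moving like $\alpha_j\log t$, in the spirit of \cite{GK}, and on a \L ojasiewicz inequality for a pair of functions. The latter is inspired by the proof of Thom's gradient conjecture by Kurdyka, Mostowski and Parusi\'nski \cite{KMP}.

\section{Estimates between the fronts}\label{necks}

Constants $c,C>0$ depend on $V$, $M_0$ and the compact set of fronts at hand. The exponent $\gamma\in(0,\frac12)$ may be decreased finitely many times. For a map $u$ we write $f=u''-\nabla V(u)$, so that $f=v_t$ when $u=v(t)$.

The energy bound gives a uniform bound on $v$, and hence on its derivatives for $t\ge1$. Since $f$ solves the heat equation with the bounded potential $\nabla^2V(v)$, we have
\begin{equation}\label{smooth}
\|f(t)\|^2+\|f(t)\|_\infty^2\le C\int_{t-1}^t\|f\|^2\qquad(t\ge1).
\end{equation}
In the next two lemmas the well is $\sigma=0$ and $\kappa=\kappa_\sigma$.

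\begin{lemma}\label{tail}
There is $r_0>0$ such that, for $|y|\le r_0$, the equation $p''=\nabla V(p)$ has a unique small solution $p_y$ on $[0,\infty)$ with $p_y(0)=y$. It satisfies
\[
|p_y(x)-\omega(y)e^{-\kappa x}|+|p_y'(x)+\kappa\,\omega(y)e^{-\kappa x}|\le Ce^{-(1+2\gamma)\kappa x},
\]
where $\omega(y)\in\ker(\nabla^2V(0)-\kappa^2)$. This expansion may be differentiated in $y$, and it depends analytically on $y$ if $V$ is analytic.
\end{lemma}

\begin{proof}
Choose $\gamma$ so that $\kappa'=(1+2\gamma)\kappa$ is less than $2\kappa$ and less than the square roots of the other eigenvalues. Consider the Banach space of functions $\omega e^{-\kappa x}+w$, with $\omega$ in the least eigenspace and $w,w',w''$ continuous and $O(e^{-\kappa'x})$. Diagonalizing $\nabla^2V(0)$, one sees that $p\mapsto(p''-\nabla^2V(0)p,\,p(0))$ is an isomorphism from this space onto $\{g\in C^0:g=O(e^{-\kappa'x})\}\times\R^k$. The nonlinear terms are $O(e^{-2\kappa x})$, so the implicit function theorem applies. Uniqueness follows from the strict convexity of $V$ near $0$ and the maximum principle.
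\end{proof}

Set $f_*=e^{-c|\cdot|}*|f|$, with $c$ small. Then $\|f_*\|+\|f_*\|_\infty\le C\|f\|$.

\begin{lemma}\label{neck}
Let $|u|\le r_0$ on $[0,\ell]$, with $\ell\ge1$ and $r_0$ small. Set $p=p_{u(0)}$ and $\tilde p(x)=p_{u(\ell)}(\ell-x)$. Then $w=u-p-\tilde p$ satisfies
\[
|w|+|w'|\le C(e^{-\kappa\ell}+f_*)\qquad\text{on }[0,\ell].
\]
The same holds for $\ell=\infty$, with $\tilde p=0$.
\end{lemma}

\begin{proof}
We have $w''=B(x)w+f+g$, where $B$ is bounded and symmetric, $B\ge c^2$, and
\[
|g|=|\nabla V(p+\tilde p)-\nabla V(p)-\nabla V(\tilde p)|\le C|p||\tilde p|\le Ce^{-\kappa\ell}.
\]
Hence $-|w|''+c^2|w|\le|f|+Ce^{-\kappa\ell}$ in the sense of distributions. Also $|w|\le Ce^{-\kappa\ell}$ at the endpoints. The maximum principle gives the bound on $w$. The bound on $w'$ follows from the equation on unit intervals.
\end{proof}

Let $\mathcal K$ be a compact set of fronts, centered or not. Fix $R\ge2$ such that its elements are within $r_0/2$ of their limits for $|x|\ge R$. Their tails are then given by Lemma \ref{tail}. In particular $\omega^\pm$, the mass and the center of energy are continuous on $\mathcal K$.

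Let $u$ be $\delta$-close to a chain with profiles in $\mathcal K$, with $\delta$ small and $\|f\|\le1$. Set
\[
\rho(x)=\min_j|x-a_j|,\qquad m_j=\tfrac12(a_j+a_{j+1}),\qquad \mathcal R=\Omega^{1+\gamma}+\Omega^{1/2}\|f\|+\|f\|^2 ,
\]
with $m_0=-\infty$ and $m_q=+\infty$. We detach the $j$-th front as follows. Let $u_j=u(\cdot+a_j)$ on $[-R,R]$. For $\pm x\ge R+1$, let $u_j$ be the decaying solution of Lemma \ref{tail} which takes the value $u(a_j\pm R)$ at $\pm R$. In between, interpolate with a fixed cut-off function. Define $\omega_j^\pm=\omega^\pm(u_j)$ by \eqref{omega}. Then $\omega_j^\pm$ is a Lipschitz function of $u(a_j\pm R)$, so that $\omega_j^\pm-\omega^\pm(U_j)\to0$ uniformly as $\delta\to0$.

\begin{lemma}\label{mid}
We have $\|\E'(u_j)\|\le C(\Omega+\|f\|)$. On the component of $\{\rho\ge R\}$ where $u$ is near $\sigma_j$,
\begin{equation}\label{point}
|u-\sigma_j|+|u'|\le C(e^{-\kappa_j\rho}+f_*).
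\end{equation}
For $1\le j<q$, up to errors $O(\Omega^{1/2+\gamma}+\|f\|)$,
\begin{equation}\label{values}
u(m_j)-\sigma_j=(\omega_j^++\omega_{j+1}^-)e^{-\kappa_jd_j/2},\qquad u'(m_j)=\kappa_j(\omega_{j+1}^--\omega_j^+)e^{-\kappa_jd_j/2}.
\end{equation}
Consequently
\begin{equation}\label{xi}
\xi(m_j)=-2\kappa_j^2\,\omega_j^+\cdot\omega_{j+1}^-\,e^{-\kappa_jd_j}+O(\mathcal R).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{neck} on each component of $\{\rho\ge R\}$. Where the cut-off acts, $u-p=\tilde p+w$ is $O(\Omega+\|f\|)$ in $C^1$, and hence in $H^2$ by the equation. This gives the first assertion. Lemma \ref{tail} then gives \eqref{point} and \eqref{values}. Finally, insert \eqref{values} in the Taylor expansion of $\xi$. As both amplitudes lie in the least eigenspace, the main term is $\frac12\kappa_j^2\big(|\omega_j^+-\omega_{j+1}^-|^2-|\omega_j^++\omega_{j+1}^-|^2\big)e^{-\kappa_jd_j}$.
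\end{proof}

\begin{lemma}\label{decomp}
{\rm(i)} If $\E(u_n)\le M_0$ and $\|\E'(u_n)\|\to0$, then along a subsequence $u_n$ is $o(1)$-close to a chain with fixed centered profiles.

{\rm(ii)} If $u_n$ is $o(1)$-close to two chains with profiles in a compact set of centered fronts, these chains eventually have the same number of fronts, and their positions and profiles differ by $o(1)$.

{\rm(iii)} Under {\rm(H$_4$)}, the set $\mathcal M$ is compact.
\end{lemma}

\begin{proof}
(i) Each unit interval which meets $\{{\rm dist}(u_n,\Sigma)\ge r_0/2\}$ carries a definite amount of energy \cite[Lemma 1]{BOS}. Along a subsequence, this set therefore splits into a fixed number of groups of bounded diameter, whose mutual distances tend to infinity. Around each group, translates of $u_n$ converge in $C^1_{\rm loc}$ to a front, which we may center. By Lemma \ref{neck}, at distance larger than $r$ from the groups, the $H^1$ distance from $u_n$ to the wells is at most $Ce^{-cr}+o(1)$. This proves (i).

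(ii) The non-constant local limits of translates of $u_n$ are exactly the translates of the limits of the profiles, and centering fixes the translation.

(iii) Apply (i) to a sequence of fronts. Then $q\ge1$, because by convexity a front cannot stay near a well. If $q\ge2$, use \eqref{xi} for the pair with the largest $e^{-\kappa_jd_j}$. Since $f=0$ and $\xi=0$, we get $\omega^+(U_j)\cdot\omega^-(U_{j+1})=0$, which is excluded. So translates of the sequence converge in $H^1$. By continuity of the center, so does the sequence itself.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\noindent{\bf Step 1: reductions.} We can split $[t_0,t_1]$ into at most $1+\int\Omega$ intervals on which $\int\Omega\le1$. It is therefore enough to consider sequences with $\delta\to0$ and $\int\Omega\,dt\le1$, and to show that the left-hand side of \eqref{law} is $o(1)$. Translate time so that $t_0=0$, and set $b_j=a_j(0)$.

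We may also assume that $|a_j(t)-b_j|\le B$ for all $j$ and $t$, where $B$ is a fixed large constant. Indeed, by Lemma \ref{decomp}(ii) and the continuity of $v$, the number $q$ is constant and the jumps of $a_j$ are $o(1)$. As long as the bound $B$ holds, the conclusion and the inequality $|F_j|\le C\Omega$ bound the displacements by $C_1+o(1)$, with $C_1$ independent of $B$. So the bound $B=C_1+2$ is never reached.

From now on $\rho$ and $m_j$ refer to the points $b_j$, and $\ell_j=b_{j+1}-b_j$, with $\ell_0=\ell_q=\infty$. We apply Lemma \ref{mid} with these points and the translated profiles $U_j(\cdot-a_j+b_j)$, which lie in a compact set. This does not change $F_j$. Since $\int\|f\|^2\le\delta$, we obtain from \eqref{point}, \eqref{xi} and the Cauchy--Schwarz inequality
\begin{equation}\label{flux}
\int_0^{t_1}|\xi(m_j,t)+F_j|\,dt=o(1),\qquad\int_0^{t_1}|v_x(m_j,t)|^2dt\le C .
\end{equation}

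\noindent{\bf Step 2: decay off the fronts.} We claim that
\begin{equation}\label{decay}
e(v)\le C(\delta e^{-ct}+e^{-c\rho}),\qquad|v_t|^2\le C(\delta e^{-ct}+G(t)e^{-c\rho}),
\end{equation}
where $\sup G+\int G\le C\delta$.

On $\{\rho\ge R\}$, each of the functions $y=|v-\sigma_j|^2$, $|v_x|^2$, $|v_t|^2$ satisfies $y_t-y_{xx}+\lambda y\le0$ for some fixed $\lambda>0$. Take $c$ small, with $c+c^2\le\lambda$, and set $\chi=\sum_je^{-c|x-b_j|}$. By \eqref{smooth} and \eqref{point}, the first two functions lie below the supersolution $C(\delta e^{-ct}+\chi)$ on the parabolic boundary. This gives the first bound.

The third function satisfies $y_t-y_{xx}+\lambda y\le C\|f\|_\infty^2\chi$ on the whole line, and $y(\cdot,0)\le C\delta$. So $y\le C\delta e^{-ct}+G(t)\chi$, where $G'+cG=C\|f\|_\infty^2$ and $G(0)=0$. The bounds on $G$ follow from \eqref{smooth}.

\medskip\noindent{\bf Step 3: the center of energy.} Fix $j$. Set $r_i(t)=\min(\delta^{-1/4}+t,\ell_i/2)$, $I(t)=[b_j-r_{j-1},b_j+r_j]$ and
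\[
E(t)=\int_{I(t)}e(v),\qquad M(t)=\int_{I(t)}(x-b_j)\,e(v).
\]
We use the closeness to the chain at bounded distance from $b_j$, and \eqref{decay} elsewhere. This gives, uniformly in $t$,
\begin{equation}\label{EM}
E(t)=S_j(t)+o(1),\qquad M(t)=S_j(t)\,(a_j(t)-b_j)+o(1).
\end{equation}
By \eqref{local},
\[
\dot M=-\int_I(x-b_j)|v_t|^2+\big[(x-b_j)\,v_t\cdot v_x-\xi+(x-b_j)\,\dot x\,e(v)\big]_{\partial I},
\]
where $\dot x$ is the velocity of the endpoint. By \eqref{decay}, the time integral of the first term is $O(\delta^{1/2})$.

Consider the right endpoint. While it moves, its contribution is at most $C(\delta^{-1/4}+t)(\delta+e^{-c\delta^{-1/4}})e^{-ct}$, whose integral is $o(1)$. During that period $\int|F_j|\,dt\le C\ell_je^{-\kappa_j\ell_j}=o(1)$ as well. Afterwards the endpoint is $m_j$ and $t\ge\ell_j/4$. There, \eqref{decay} and \eqref{flux} give
\[
\ell_j\int|v_t||v_x|\,dt\le C\ell_j\big(\delta e^{-c\ell_j/4}\big)^{1/2}=o(1),
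\]
and $-\xi$ may be replaced by $F_j$. The left endpoint is treated in the same way. Hence
\[
M(t_1)-M(0)=\int_0^{t_1}(F_j-F_{j-1})\,dt+o(1).
\]
The same bounds, applied to $\dot E=-\int_I|v_t|^2+[v_t\cdot v_x+\dot x\,e(v)]_{\partial I}$, give $E(t)=E(0)+o(1)$. So $S_j(t)=S_j(0)+o(1)$, and \eqref{EM} completes the proof.\qed

\medskip\noindent{\bf Proof of Corollary \ref{C1}.} Compactness is Lemma \ref{decomp}(iii). Let $\delta$ be given by Theorem \ref{T1}. By \eqref{smooth} and Lemma \ref{decomp}(i), there is $\delta'\in(0,\delta]$ such that $v(t)$ is $\delta/2$-close to a chain with profiles in $\mathcal M$ whenever the dissipation on $[t-1,t]$ is at most $\delta'$. By continuity, a $\delta$-close chain can then be chosen piecewise constant in time. Cut $[0,\infty)$ into at most $1+M_0/\delta'$ intervals with dissipation at most $\delta'$, and remove the first unit of time from each.\qed

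\section{Reduction to finitely many variables}\label{reduction}

\subsection{One front}

Let $U$ be a front. The operator $L_U$ is self-adjoint and Fredholm. Let $\phi_1,\dots,\phi_m$ be a basis of its kernel. By uniqueness for differential equations, these functions are independent on $(-1,1)$. So there are $\psi_i\in C_c^\infty((-1,1),\R^k)$ with $\langle\psi_i,\phi_l\rangle=\delta_{il}$. The map
\[
\Xi(w,\mu)=\Big(\E'(U+w)-\sum\mu_i\psi_i,\ \langle w,\psi\rangle\Big)
\]
from $H^2\times\R^m$ to $L^2\times\R^m$ has an invertible differential at $0$. It is smooth, and analytic if $V$ is. For small $\theta\in\R^m$ define
\[
(\Phi_\theta-U,\mu(\theta))=\Xi^{-1}(0,\theta),\qquad\Gamma(\theta)=\E(\Phi_\theta)-S(U).
\]
Differentiating these relations, we find
\begin{equation}\label{LS}
\E'(\Phi_\theta)=\sum_i\partial_i\Gamma(\theta)\,\psi_i,\qquad\langle\partial_l\Phi_\theta,\psi_i\rangle=\delta_{il},\qquad L_{\Phi_\theta}\partial_l\Phi_\theta\in{\rm span}(\psi_i).
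\end{equation}
Since $\Xi^{-1}$ is Lipschitz, every $u$ close to $U$ in $H^2$ satisfies
\begin{equation}\label{lip}
\|u-\Phi_\theta\|_{H^2}+|\nabla\Gamma(\theta)|\le C\|\E'(u)\|,\qquad\text{where }\theta=\langle u-U,\psi\rangle .
\end{equation}
In particular, the fronts near $U$ are the $\Phi_\theta$ with $\nabla\Gamma(\theta)=0$. As the $\psi_i$ have compact support, the tails of every $\Phi_\theta$ are given by Lemma \ref{tail}.

Under (H$_5$) we have, near $0$,
\begin{equation}\label{loj}
|\Gamma|\le C|\nabla\Gamma|^{1+\gamma}.
\end{equation}
If $V$ is analytic, this is the \L ojasiewicz inequality \cite{BM}. In the other case the $\Phi_\theta$ are the translates of $U$, and $\Gamma=0$. In both cases the mass is locally constant on the set of fronts.

\begin{lemma}\label{tangent}
Let $U^*=\Phi_{\theta^*}$ be a front close to $U$. Then $\phi\in T_{U^*}$ if and only if $\phi\in\ker L_{U^*}$ and $\vartheta=\langle\phi,\psi\rangle$ satisfies
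\begin{equation}\label{thom}
\nabla\Gamma(\theta)\cdot\vartheta=o(|\nabla\Gamma(\theta)|)\qquad\text{as }\theta\to\theta^* .
\end{equation}
Every $\phi\in\ker L_{U^*}$ equals $D\Phi_{\theta^*}\vartheta$.
\end{lemma}

\begin{proof}
Let $\phi\in T_{U^*}$. Taking $u=U^*+sw$ with $s\to0$ gives $L_{U^*}\phi=0$, and taking $u=\Phi_\theta$ gives \eqref{thom}. Conversely, let $L_{U^*}\phi=0$ and $u\to U^*$. By \eqref{LS},
\[
\langle\E'(u),\phi\rangle=\nabla\Gamma(\theta)\cdot\vartheta+o(\|u-\Phi_\theta\|),
\]
and we conclude with \eqref{lip} and \eqref{thom}. The last assertion follows from the injectivity of $D\Xi$.
\end{proof}

\subsection{Chains}

Fix profiles $U_1,\dots,U_q$ and carry out this construction for each of them. Let $u$ be $\delta_0$-close to $(U,a)$ with $\|f\|\le\delta_0$, where $\delta_0$ is small. Set $\theta_j=\langle u(\cdot+a_j)-U_j,\psi\rangle$ and $\Phi_j=\Phi_{\theta_j}$. With $\theta=(\theta_1,\dots,\theta_q)$, define
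\[
\Gamma(\theta)=\sum_j\Gamma_j(\theta_j),\qquad W(\theta)=-2\sum_j\kappa_j\,\omega^+(\Phi_j)\cdot\omega^-(\Phi_{j+1})\,e^{-\kappa_jd_j}.
\]
By Lemma \ref{mid} and \eqref{lip},
\begin{equation}\label{close}
\|u_j-\Phi_j\|_{H^2}+|\nabla\Gamma(\theta)|\le C(\Omega+\|f\|).
\end{equation}
So we may replace $\omega_j^\pm$ by $\omega^\pm(\Phi_j)$ in \eqref{values} and \eqref{xi}.

\begin{proposition}\label{red}
Let $\partial$ be the derivative with respect to a component of $\theta_j$. Then
\begin{align}
\E(u)-\sum S_j&=\Gamma+W+O(\mathcal R),\label{redE}\\
-\langle f(\cdot+a_j),\partial\Phi_j\rangle&=\partial\Gamma+\partial W+O(\mathcal R).\label{redG}
\end{align}
Under {\rm(H$_5$)} we have in particular
\begin{equation}\label{chainloj}
\Big|\E(u)-\sum S_j\Big|\le C\big(\|f\|^{1+\gamma}+\Omega\big).
\end{equation}
\end{proposition}

\begin{proof}
Assume that $a_j=0$. On the cell $J=(m_{j-1},m_j)$ set $h=u-\Phi_j$, and write $\phi=\partial\Phi_j$ and $L=L_{\Phi_j}$. By construction $h$ is orthogonal to the $\psi_i$. Lemma \ref{neck} and \eqref{close} give, for $x\ge0$,
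\[
|h|+|h'|\le Ce^{-\kappa_j(d_j-x)}+\tilde h,\qquad\text{where }\|\tilde h\|+\|\tilde h\|_\infty\le C(\Omega+\|f\|),
\]
and symmetrically for $x\le0$. By Lemma \ref{tail}, $|\phi|\le Ce^{-\kappa_jx}$ for $x\ge0$, and similarly for $x\le 0$. Hence
\begin{equation}\label{h}
\|h\|_{H^1(J)}\le C(\Omega^{1/2}+\|f\|),\qquad\int_J\big(|h|^2|\phi|+|h|^3+|f||h|\big)+\int_{\R\setminus J}|f||\phi|\le C\mathcal R .
\end{equation}
Write $\kappa=\kappa_j$, $d=d_j$, $\omega^+=\omega^+(\Phi_j)$ and $\omega^-=\omega^-(\Phi_{j+1})$. By \eqref{values}, at $m_j$ we have $h=\omega^-e^{-\kappa d/2}$ and $h'=\kappa\omega^-e^{-\kappa d/2}$, up to $O(\Omega^{1/2+\gamma}+\|f\|)$. The equation for $h$ is
\begin{equation}\label{eqh}
-f=\E'(\Phi_j)+Lh+O(|h|^2).
\end{equation}
Multiply it by $\phi$ and integrate over $J$. By \eqref{LS} we have $\int_J h\cdot L\phi=0$, so that
\[
-\langle f,\phi\rangle=\partial\Gamma+[h\cdot\phi'-h'\cdot\phi]_{\partial J}+O(\mathcal R).
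\]
The term at $m_j$ is $-2\kappa\,\partial\omega^+\cdot\omega^-e^{-\kappa d}+O(\mathcal R)$, and the term at $m_{j-1}$ is analogous. Their sum is $\partial W+O(\mathcal R)$, which proves \eqref{redG}.

Next, expand the energy to second order in $h$ and integrate by parts. Since $\int_J\E'(\Phi_j)\cdot h=0$, \eqref{eqh} and \eqref{h} give
\[
\int_Je(u)=\E(\Phi_j)-\int_{\R\setminus J}e(\Phi_j)+\big[\Phi_j'\cdot h+\tfrac12h'\cdot h\big]_{\partial J}+O(\mathcal R).
\]
The right tail and the term at $m_j$ add up to
\[
\kappa\big(-\tfrac12|\omega^+|^2-\omega^+\cdot\omega^-+\tfrac12|\omega^-|^2\big)e^{-\kappa d}+O(\mathcal R).
\]
The next cell contributes the same expression with $\omega^+$ and $\omega^-$ exchanged. Summing over the cells gives \eqref{redE}. Finally, \eqref{chainloj} follows from \eqref{redE}, \eqref{loj} and \eqref{close}.
\end{proof}

By a finite covering, the constants of this section are uniform for profiles in a compact set.

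\section{Proof of Theorem \ref{T2}}

Translate time so that $t_n=0$. It suffices to prove the result on an interval $[0,\min(s_0,s_1)]$, where $s_1>0$ is uniform for $U^0$ in a compact set. Repeating the argument and taking a diagonal subsequence then gives the theorem.

\medskip\noindent{\bf Step 1: compactness in time.} By \eqref{smooth}, $\|f\|\to0$ uniformly on $[0,s_0T_n]$. In particular $\|\partial_{xx}v_n\|$ is bounded. So there is $\delta_1>0$ such that Proposition \ref{red} applies, with the chain $(U^0,a^n)$, as long as $\|v_n(t)-v_n(0)\|\le\delta_1$. During that time $Y=\E(v_n)-\sum S_j$ satisfies
\[
\dot Y=-\|f\|^2,\qquad|Y|\le C_0(\|f\|^{1+\gamma}+T_n^{-1}),\qquad\sup|Y|=o(1).
\]
The times at which $|Y|>2C_0/T_n$ form an initial and a final interval. On them $\|f\|\ge c|Y|^{1/(1+\gamma)}$. Integrating with respect to $Y$, we find that on these intervals
\[
\int\|f\|\,dt\le C\sup|Y|^{\frac\gamma{1+\gamma}}=o(1),\qquad\int dt\le CT_n^{\frac{1-\gamma}{1+\gamma}}=o(T_n).
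\]
On the remaining interval $\int\|f\|^2dt\le4C_0/T_n$. Therefore
\[
\|v_n(s'T_n)-v_n(sT_n)\|\le C|s'-s|^{1/2}+o(1),
\]
and the bound $\delta_1$ is not reached for $s\le s_1=c\delta_1^2$.

Along a subsequence, the coordinates $\theta^n(s)$ of $v_n(sT_n)$ converge uniformly to a curve $\theta(s)$ of class $H^1$. By \eqref{close} and \eqref{h}, $U_j(s)=\Phi_{\theta_j(s)}$ is a front, and $v_n(sT_n)$ is $o(1)$-close to $(U(s),a^n)$.

\medskip\noindent{\bf Step 2: the limit equation.} Fix a compact interval of values of $s$ which avoids the two endpoints. There $T_n\|f\|$ is bounded in $L^2(ds)$. Hence $T_nf(\cdot+a_j^n)\rightharpoonup\dot U_j$ weakly in $L^2(dx\,ds)$, and $T_n\mathcal R\to0$ in $L^1(ds)$. By \eqref{close}, $\zeta_n=T_n\nabla\Gamma_j(\theta_j^n)$ is bounded in $L^2(ds)$. We may assume that $\zeta_n\rightharpoonup\zeta$ and that $|\zeta_n|$ converges weakly. Multiplying \eqref{redG} by $T_n$, we obtain almost everywhere
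\begin{equation}\label{limit}
-\langle\dot U_j,D\Phi_{\theta_j}\vartheta\rangle=\zeta\cdot\vartheta+\nabla_{\theta_j}W_\infty\cdot\vartheta\qquad\text{for all }\vartheta,
\end{equation}
where $W_\infty=-2\sum\kappa_i\beta_i\,\omega^+(\Phi_i)\cdot\omega^-(\Phi_{i+1})$.

By Mazur's lemma, suitable convex combinations of the pairs $(\zeta_n,|\zeta_n|)$, with indices tending to infinity, converge for almost every $s$. Fix such an $s$, and let $\phi=D\Phi_{\theta_j}\vartheta\in T_{U_j(s)}$. By \eqref{thom}, $\zeta_n(s)\cdot\vartheta=o(|\zeta_n(s)|)$, and so $\zeta(s)\cdot\vartheta=0$. Thus \eqref{limit} reduces to \eqref{flow}.

\medskip\noindent{\bf Step 3: the velocity is tangent.} Differentiating $\E'(U_j(s))=0$ gives $\dot U_j\in\ker L_{U_j}$ almost everywhere. We use the existence of Thom stratifications \cite{KP,Lo}, in the following form. \emph{If $\Gamma$ is real analytic near $0$, its critical set in a small ball is a finite union of $C^1$ submanifolds $X$, such that \eqref{thom} holds whenever $\theta^*\in X$ and $\vartheta$ is tangent to $X$ at $\theta^*$.} An absolutely continuous curve is tangent to $X$ at almost every time which it spends in $X$. By Lemma \ref{tangent}, $\dot U_j\in T_{U_j}$ almost everywhere.\qed

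\section{Proof of Theorem \ref{T3}}

Under (H$_4$) and (H$_5$), the mass takes finitely many values on $\mathcal M$, and $|F_j|$ is comparable to $e^{-\kappa_jd_j}$. On a time interval with small dissipation, $v$ is close to chains with profiles in $\mathcal M$. By Lemma \ref{decomp}(ii), their wells, their masses and the signs of their forces are constant. For $P\in\R^{q-1}$, with $P_0=P_q=0$, set
\[
(AP)_j=\frac{P_j-P_{j-1}}{S_j}+\frac{P_j-P_{j+1}}{S_{j+1}} .
\]
The motion law for the gaps then reads $\dot d=-AF$. The matrix $A$ is symmetric and positive definite, with non-positive off-diagonal entries. Hence the inverses of its principal submatrices have non-negative entries.

\begin{lemma}\label{gap}
There are $\delta,C>0$ such that $\Omega(t)\le C/T$ whenever $t\ge T+1$ and the dissipation on $[t-T-1,t+T]$ is at most $\delta$.
\end{lemma}

\begin{proof}
Otherwise there are sequences with $\delta\to0$ and $T\Omega(t)\to\infty$. Choose $t'$ at which $(T-|t'-t|)\Omega(t')$ is at least half its supremum, and set $\Omega'=\Omega(t')$. Then $\Omega\le4\Omega'$ on an interval centered at $t'$ whose length is much larger than $1/\Omega'$.

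Along a subsequence, $e^{-\kappa_jd_j(t')}/\Omega'\to\beta_j$, and the functions $s\mapsto\int_{t'}^{t'+s/\Omega'}F_j\,dt$ converge locally uniformly to Lipschitz functions $P_j$ on $\R$. By Theorem \ref{T1}, the increments of $d$ converge to $-AP$. So $P_j$ is monotone, $P_j(0)=0$, and
\[
c\,\beta_je^{\kappa_j(AP)_j}\le|\dot P_j|\le C\beta_je^{\kappa_j(AP)_j}\le4C .
\]
The set $J=\{j:\beta_j>0\}$ is not empty. We have $P_j=0$ for $j\notin J$, and $(AP)_j$ is bounded above for $j\in J$. Hence all the $P_j$ are bounded above on $\R$.

Take $j\in J$. On the half-line where $P_j\ge0$, the function $(AP)_j$ is bounded below. So $|\dot P_j|$ is bounded away from zero there, and $P_j$ is not bounded above. This is a contradiction.
\end{proof}

By Helly's theorem, along a subsequence $\E(v^\eps(e^{\tau/\eps}))$ converges to a non-increasing function of $\tau$. Between any two values of $\tau$ there are times at which $\|f\|=o(1)$. By Lemma \ref{decomp}(i), the value of the limit at each continuity point is therefore the total mass of a chain. There are finitely many such masses below $M_0$, so the limit is a step function. Let $\tau_1,\dots,\tau_N$ be its jumps.

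On compact subsets of $(\tau_i,\tau_{i+1})$ the dissipation tends to zero. So Theorem \ref{T1} applies with $\eta=o(1)$, and $t\,\Omega(t)\le C$ by Lemma \ref{gap}. The functions $\eps a_j(e^{\tau/\eps})$ are locally bounded by \eqref{bos}. Since $\eps F_j\,dt=tF_j\,d\tau$, along a further subsequence they converge locally uniformly to Lipschitz functions $x_j$, while $-tF_j$ converges weakly-$*$ to some $p_j$. This proves assertion 1. Moreover
\[
S_j\dot x_j=p_{j-1}-p_j,\qquad\kappa_j(x_{j+1}-x_j)\ge\tau,
\]
and $p_j=0$ almost everywhere on the set where this inequality is strict.

Let $J(\tau)$ be the set of indices for which equality holds. For almost every $\tau$ and all $j\in J(\tau)$, we have $(Ap)_j=\dot x_{j+1}-\dot x_j=1/\kappa_j$. It follows that $p\ge0$. Therefore $\dot x_{j+1}-\dot x_j\le0$ wherever $p_j=0$.

This has two consequences. First, for an attractive pair $p_j\le0$, so $p_j=0$ and the gap does not increase. It cannot meet the constraint inside the interval, which is assertion 3. Second, an index which belongs to $J(\tau)$ stays in it. So $\Lambda_j=\int_{\tau_i}^\tau p_j$ is non-negative, vanishes for $j\notin J(\tau)$, and satisfies
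\[
S_j\big(x_j(\tau)-x_j(\tau_i^+)\big)=\Lambda_{j-1}-\Lambda_j .
\]
These are the optimality conditions of the strictly convex problem \eqref{proj}.\qed

\section{Convergence to a single chain}

We prove Theorem \ref{T4}. As $t\to\infty$, $v(t)$ is $o(1)$-close to chains $(U(t),a(t))$ with profiles in $\mathcal M$ and with constant wells, masses and signs. We have
\[
Y(t):=\E(v(t))-\sum S_j=\int_t^\infty\|f\|^2 .
\]
If $q=0$ there is nothing to prove. If $q=1$, then $Y\le C\|f\|^{1+\gamma}$ by \eqref{chainloj}. Hence $\int^\infty\|f\|\,dt<\infty$, and $v(t)$ converges in $L^2$, and in $H^1$ by interpolation. From now on $q\ge2$. We shall need the following inequality.

\begin{lemma}\label{pair}
Let $\Gamma$ and $H$ be real analytic near $0\in\R^m$, with $\Gamma(0)=H(0)=0$. There are $\gamma,C>0$ such that, near $0$ and for every $\lambda\in\R$,
\[
|H|\le C|\nabla H+\lambda\nabla\Gamma|^{1+\gamma}+|\Gamma|^\gamma .
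\]
\end{lemma}

\begin{proof}
We use standard properties of bounded subanalytic sets and functions \cite{BM,DM}: subanalytic selections exist, and functions of one variable have Puiseux expansions. On a small closed ball we have $|\Gamma|^{1-\beta}\le C|\nabla\Gamma|$ for some $\beta\in(0,1)$. Fix an integer $N>1/\beta$. The claim is clear outside $X=\{|\Gamma|\le|H|^N\}$. Set
\[
\Delta={\rm dist}(\nabla H,\R\nabla\Gamma),\qquad \Delta_*(r)=\inf\{\Delta(\theta):\theta\in X,\ |H(\theta)|=r\}.
\]
It suffices to show that $\Delta_*(r)\ge cr^\nu$ for small $r>0$ and some $\nu<1$.

If this fails, then $\Delta_*(r)\le Cr$ by the Puiseux expansion. So there is a subanalytic arc $\theta(r)\in X$ along which $|H|=r$ and $\Delta\le C'r$. Near $r=0$ this arc is $C^1$ and has finite length, and $\Gamma(\theta(r))$ is either identically zero, or monotone and non-zero. In the second case, the projection of $\nabla H$ on $\R\nabla\Gamma$ is $\lambda\nabla\Gamma$ with $|\lambda|\le C|\Gamma|^{\beta-1}$. In both cases
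\[
1=\Big|\frac{d}{dr}H\Big|\le C'r|\dot\theta|+C\frac d{dr}|\Gamma|^\beta .
\]
Integrating from $0$ to $r$ gives $r\le o(r)+Cr^{N\beta}$, which is absurd.
\end{proof}

\noindent{\bf Step 1: the gaps.} We claim that all pairs are repulsive, that $a_j(t)=\alpha_j\log t+o(\log t)$, and that $y_j=d_j-\kappa_j^{-1}\log t$ is bounded.

Apply Theorem \ref{T3} with $v^\eps=v$. There is no jump, and $x(0^+)=0$ by \eqref{bos}. The vector $p=A^{-1}(\kappa_j^{-1})_j$ has positive entries, so the solution of \eqref{proj} is $\alpha\tau$. This proves the first two claims.

By Lemma \ref{gap}, $y_j\ge-C$. So $Q_j=-tF_j$, which is comparable to $e^{-\kappa_jy_j}$, is bounded. For $t\le t'\le2t$, Theorem \ref{T1} gives
\[
y(t')-y(t)=A\int_t^{t'}(Q-p)\,\frac{ds}s+o(1).
\]
We have $y\cdot Q\le C$ and $y\cdot p\ge c|y|-C$. Hence the increment of $y\cdot A^{-1}y$ between $t$ and $2t$ is at most $C-c|y(t)|$ for large $t$. So $y$ is bounded.

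\medskip\noindent{\bf Step 2: decay of the energy.} By \eqref{chainloj}, $Y\le C_0(\|f\|^{1+\gamma}+1/t)$. If $Y(t)>4C_0/t$, then $\dot Y\le-cY^{2/(1+\gamma)}$ on $[t/2,t]$. This gives $Y(t)\le Ct^{-(1+\gamma)/(1-\gamma)}$, a contradiction for large $t$. In view of \eqref{smooth}, we obtain
\[
Y(t)\le\frac Ct,\qquad\|f(t)\|\le Ct^{-1/2},\qquad\int_t^{2t}(\|f\|+\|f\|_\infty)\le C .
\]
Below, $\nu$ denotes a small positive exponent which may decrease from line to line. We call a function \emph{negligible} if it is $O\big(t^{-\nu}(\|f\|+\|f\|_\infty+t^{-1})\big)$. The integral of its absolute value over $(t,\infty)$ is then $O(t^{-\nu})$. The quantities $\mathcal R$ and $\Gamma$ are negligible, the second by \eqref{loj} and \eqref{close}.

\medskip\noindent{\bf Step 3: a monotonicity formula.} Choose numbers $n_0<\alpha_1<n_1<\dots<\alpha_q<n_q$, and let $I_j(t)=[n_{j-1}\log t,\,n_j\log t]$. Define
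\[
M_j=\int_{I_j}(x-\alpha_j\log t)\,e(v),\qquad Z=\sum_j\alpha_j\mathbf 1_{I_j}v_x,
\]
\[
g=tY+\sum_j\alpha_jM_j,\qquad D=\|tv_t+Z\| .
\]
We claim that
\begin{equation}\label{mono}
\dot g=-D^2/t+\mathcal N,\qquad\text{with $\mathcal N$ negligible.}
\end{equation}
At distance at least $c\log t$ from the fronts, \eqref{point} shows that $v-\sigma_j$ and $v_x$ are $O(t^{-\nu})$, both pointwise and in $L^2$. Moreover $e(v)=|v_x|^2-\xi$, and $\|\xi\|_\infty\le C\|f\|$ by \eqref{local}. So, up to negligible terms,
\[
\dot M_j=-\int_{I_j}f\cdot v_x-\frac{\alpha_j}t\int_{I_j}|v_x|^2 ,
\]
and consequently
\[
\dot g=Y-t\|f\|^2-\langle Z,f\rangle-\frac{\|Z\|^2}t=-\frac{D^2}t+Y+\langle Z,f\rangle .
\]
Again up to negligible terms, $Y=W$ by \eqref{redE}, whereas \eqref{local} and \eqref{xi} give
\[
\langle Z,f\rangle=\sum_j\alpha_j\big(\xi(m_j)-\xi(m_{j-1})\big)=-\sum_j\frac{\xi(m_j)}{\kappa_j}=-W .
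\]
This proves \eqref{mono}.

Suppose that Proposition \ref{red} is used with positions $\alpha_j\log t+b_j$, where $|b_j|\le c\log t$ with $c$ small and the differences $b_{j+1}-b_j$ are bounded. Then \eqref{h} and \eqref{point} give
\begin{equation}\label{Mj}
M_j=M(\Phi_j)+S_jb_j+O(t^{-\nu}),\qquad\text{where }M(\Phi)=\int_\R x\,e(\Phi).
\end{equation}
Since $\sum S_j\alpha_j=0$, the sum $\sum\alpha_jS_jb_j$ depends only on those differences. By Step 1, $g$ is therefore bounded. By \eqref{mono}, it has a limit $g_\infty$, and $\int^\infty D^2\,dt/t<\infty$.

\medskip\noindent{\bf Step 4: a \L ojasiewicz inequality for $g$.} Choose $t_n\to\infty$ such that $D(t_n)\le1$, $U(t_n)\to U^*$ and $y(t_n)\to y^*$. Define $b^n$ by $b_1^n=a_1(t_n)-\alpha_1\log t_n$ and $b_{j+1}^n-b_j^n=y_j^*$. For $t\ge t_n$ we apply Proposition \ref{red} with the chain $(U^*,\alpha\log t+b^n)$, as long as $v(t)$ remains $\delta_0$-close to it. The coordinates $\theta(t)$ satisfy $\theta(t_n)\to0$. The function
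\[
H(\theta)=tW(\theta)+\sum_j\alpha_j\big(M(\Phi_j)+S_jb_j^n\big)
\]
depends neither on $t$ nor on $n$. It is analytic if $V$ is. In the other case of (H$_5$), $\Gamma=0$ and $H$ is analytic in the translation parameters, which are smooth coordinates. So Lemma \ref{pair} applies to $\Gamma$ and $H-H(0)$.

Consider a time at which $D\le1$. Then $\|f\|\le C/t$, so that $t(\mathcal R+|\Gamma|)\le Ct^{-\gamma}$. By \eqref{redE} and \eqref{Mj},
\[
g=H(\theta)+O(t^{-\nu}).
\]
Taking $t=t_n$, we find $g_\infty=H(0)$. Next, an integration by parts and \eqref{LS} give $\partial M(\Phi_j)=-\langle\Phi_j',\partial\Phi_j\rangle+O(|\nabla\Gamma|)$. Together with \eqref{redG} and \eqref{h}, this yields
\[
\partial H+t\,\partial\Gamma=-\big\langle(tf+Z)(\cdot+\alpha_j\log t+b_j^n),\,\partial\Phi_j\big\rangle+O(t^{-\nu}).
\]
Hence $|\nabla H+t\nabla\Gamma|\le C(D+t^{-\nu})$, and Lemma \ref{pair} gives
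\begin{equation}\label{gloj}
|g-g_\infty|\le C(D^{1+\gamma}+t^{-\nu}).
\end{equation}
This also holds when $D\ge1$, because $g$ is bounded. The constants do not depend on $n$.

\medskip\noindent{\bf Step 5: conclusion.} With the final value of $\nu$, set
\[
\tilde g=g-g_\infty+\int_t^\infty|\mathcal N|+t^{-\nu},\qquad\tilde D=D+t^{-\nu/2}.
\]
By \eqref{mono}, $-t\,d\tilde g/dt\ge c\tilde D^2$, so $\tilde g$ decreases to $0$. By \eqref{gloj}, $\tilde g\le C\tilde D^{1+\gamma}$. Therefore, as long as Step 4 applies,
\[
\int_{t_n}^t\tilde D\,\frac{ds}s\le C\,\tilde g(t_n)^{\gamma/(1+\gamma)} .
\]
On the other hand, $t\dot\theta_j$ is obtained by testing $tv_t+\alpha_jv_x$ against translates of the $\psi_i$ which are supported in $I_j$. So $t|\dot\theta|\le CD$, and the length of the curve $\theta(t)$, $t\ge t_n$, tends to zero as $n\to\infty$.

By \eqref{h}, the distance from $v(t)$ to the reference chain is at most $C|\theta|+o(1)$. For a large fixed $n$ it therefore never reaches $\delta_0$, and $\theta(t)$ converges. By \eqref{close} the limits of the $\Phi_j$ are fronts, which we center by modifying $b_j$. Finally, Theorem \ref{T1} on $[t,2t]$ gives $S_j\alpha_j=\lim t(F_j-F_{j-1})$, which is \eqref{bj}.\qed

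\section{Generic potentials}\label{generic}

Adding to $V$ a small multiple of a suitable polynomial times $e^{-|y|^2}$, we can make the least eigenvalue at each well simple. Let $\Pi(y)=e^{-|y|^2}\prod_{\sigma\in\Sigma}|y-\sigma|^4$, and let $h_1,h_2,\dots$ be the products of $\Pi$ by the monomials. We multiply them by positive constants so that $|h_i|\le1$ on the complex ball of radius $i$, and $|h_i|\le\min(1,{\rm dist}(\cdot,\Sigma)^4)$ and $|\nabla h_i|\le1$ on $\R^k$.

For $b$ in a small open ball $\mathcal B$ of $\ell^1$, the potential $V_b=V+\sum b_ih_i$ satisfies (H$_1$)--(H$_3$), with the same wells and the same Hessians at the wells. It is analytic if $V$ is.

\begin{proposition}
Assume that the least eigenvalue at each well is simple. For $b$ in a residual subset of $\mathcal B$, every front of $V_b$ satisfies $\ker L_U=\R U'$ and $\omega^\pm(U)\ne0$. In particular $V_b$ satisfies {\rm(H$_4$)} and {\rm(H$_5$)}.
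\end{proposition}

\begin{proof}
Fix wells $\sigma^\pm$ and a smooth map $\bar u$ equal to $\sigma^\pm$ near $\pm\infty$. Let $\nu=0$ or $\nu=(1+\gamma)\kappa_{\sigma^+}$, with $\gamma$ as in Lemma \ref{tail}. Let $H^2_\nu$ and $L^2_\nu$ be the spaces of maps $w$ such that $(1+e^{\nu x})w$ lies in $H^2$ and $L^2$ respectively. For non-constant $u\in\bar u+H_\nu^2$ and $s\in\R$, set
\[
\mathcal F(u,s,b)=-u''-su'+\nabla V_b(u)\in L^2_\nu .
\]
Multiplying by $u'$, we see that at a zero $s=0$ and $u=U$ is a front. There $D_{(u,s)}\mathcal F$ is Fredholm. Its index is $1$ if $\nu=0$. It is $0$ otherwise, because the weight excludes exactly one decaying mode.

We check that the full differential is onto. Let $\phi$ annihilate its range. Then $L_U\phi=0$, $\phi$ decays at $-\infty$, $\int\phi\cdot U'=0$, and $\int\nabla h_i(U)\cdot\phi=0$ for all $i$. Polynomials are dense in $C^1$ on compact sets. So the last relation extends to every $h\in C_c^\infty(\R^k\setminus\Sigma)$.

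We have $|U'|^2=2V_b(U)>0$. Suppose that $U(x)=U(x')$ with $x\ne x'$. If $U'(x)=U'(x')$, then $U$ is periodic. If $U'(x)=-U'(x')$, then $U'$ vanishes at the midpoint. Both are impossible, so the two velocities are independent. Such pairs $(x,x')$ are therefore isolated, and $U(x)$ is visited only once for all but countably many $x$.

At such an $x$, the vector $\phi(x)$ is parallel to $U'(x)$. Otherwise we could choose $h$ supported near $U(x)$, vanishing along the curve, with $\nabla h(U)\cdot\phi\ge0$ and not identically zero. By continuity $\phi=\lambda(x)U'$ on $\R$. The Wronskian $\phi'\cdot U'-\phi\cdot U''=\lambda'|U'|^2$ is constant and tends to zero at $-\infty$. So $\lambda$ is constant, and $\int\phi\cdot U'=0$ gives $\phi=0$.

By the Sard--Smale theorem \cite{Sm}, for $b$ in a residual set, $D_{(u,s)}\mathcal F$ is onto at every zero. Its kernel contains $(U',0)$, and its dimension equals the index. For $\nu=0$ this means that $\ker L_U=\R U'$. For $\nu>0$ it means that there is no zero, so that $\omega^+(U)\ne0$ for every front by Lemma \ref{tail}. Intersecting over the pairs of wells and reflecting $x$, we also get $\omega^-(U)\neq0$. As the least eigenspaces are lines, (H$_4$) follows.
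\end{proof}

\begin{thebibliography}{99}

\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, \emph{Slow motion for gradient systems with equal depth multiple-well potentials}, J. Differential Equations 250 (2011); arXiv:0909.5315.

\bibitem{BS} F. Bethuel and D. Smets, \emph{On the motion law of fronts for scalar reaction-diffusion equations with equal depth multiple-well potentials}, Chin. Ann. Math. Ser. B 38 (2017).

\bibitem{BS2} F. Bethuel and D. Smets, \emph{The motion law of fronts for scalar reaction-diffusion equations with multiple wells: the degenerate case}, arXiv:1312.4980.

\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem{BK} L. Bronsard and R. V. Kohn, \emph{On the slowness of phase boundary motion in one space dimension}, Comm. Pure Appl. Math. 43 (1990).

\bibitem{CP} J. Carr and R. L. Pego, \emph{Metastable patterns in solutions of $u_t=\eps^2u_{xx}-f(u)$}, Comm. Pure Appl. Math. 42 (1989).

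\bibitem{Ch} X. Chen, \emph{Generation, propagation, and annihilation of metastable patterns}, J. Differential Equations 206 (2004).

\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem{Ei} S.-I. Ei, \emph{The motion of weakly interacting pulses in reaction-diffusion systems}, J. Dynam. Differential Equations 14 (2002).

\bibitem{FH} G. Fusco and J. K. Hale, \emph{Slow-motion manifolds, dormant instability, and singular perturbations}, J. Dynam. Differential Equations 1 (1989).

\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Gr} C. P. Grant, \emph{Slow motion in one-dimensional Cahn--Morral systems}, SIAM J. Math. Anal. 26 (1995).

\bibitem{JR} R. Joly and E. Risler, \emph{Generic transversality of travelling fronts, standing fronts, and standing pulses for parabolic gradient systems}, preprint (2023).

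\bibitem{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, \emph{Proof of the gradient conjecture of R. Thom}, Ann. of Math. 152 (2000).

\bibitem{KP} K. Kurdyka and A. Parusi\'nski, \emph{$w_f$-stratification of subanalytic functions and the \L ojasiewicz inequality}, C. R. Acad. Sci. Paris S\'er. I 318 (1994).

\bibitem{Lo} T. L. Loi, \emph{Verdier and strict Thom stratifications in o-minimal structures}, Illinois J. Math. 42 (1998).

\bibitem{Ma} N. S. Manton, \emph{An effective Lagrangian for solitons}, Nuclear Phys. B 150 (1979).

\bibitem{Mo} J.-J. Moreau, \emph{Evolution problem associated with a moving convex set in a Hilbert space}, J. Differential Equations 26 (1977).

\bibitem{OR} F. Otto and M. G. Reznikoff, \emph{Slow motion of gradient flows}, J. Differential Equations 237 (2007).

\bibitem{Ri} E. Risler, \emph{Global relaxation of bistable solutions for gradient systems in one unbounded spatial dimension}, preprint (2016).

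\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).

\bibitem{ZM} S. Zelik and A. Mielke, \emph{Multi-pulse evolution and space-time chaos in dissipative systems}, Mem. Amer. Math. Soc. 198 (2009).

\end{thebibliography}
\end{document}
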